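\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\F{\mathbb F}
\def\A{\mathbb A}\def\P{\mathbb P}\def\V{\mathbb V}\def\Gm{\mathbb G_m}
\def\fX{\mathfrak X}\def\fY{\mathfrak Y}\def\fZ{\mathfrak Z}
\def\fU{\mathfrak U}\def\fV{\mathfrak V}\def\fW{\mathfrak W}
\def\fG{\mathfrak G}\def\fH{\mathfrak H}\def\fC{\mathfrak C}
\def\fD{\mathfrak D}\def\fM{\mathfrak M}\def\fS{\mathfrak S}
\def\O{\mathcal O}\def\B{\mathbf B}\def\GL{\mathrm{GL}}
\def\KH{K\mskip-1mu H}\def\KW{K\mskip-1mu W}
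\def\Perf{\mathrm{Perf}}\def\QCoh{\mathrm{QCoh}}\def\Coh{\mathrm{Coh}}
\def\Stk{\mathrm{Stk}}\def\Rep{\mathrm{Rep}}\def\minus{\smallsetminus}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}\DeclareMathOperator*{\colim}{colim}

\title{Cdh descent in the homotopy $K$-theory of stacks with affine stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend homotopy $K$-theory to a cdh sheaf on all quasi-compact quasi-separated algebraic stacks with affine stabilizers, in any characteristic, and we show that it agrees with $K$-theory on regular stacks. On finite-dimensional noetherian stacks with quasi-affine diagonal, it is the cdh sheafification of $K$-theory and satisfies Weibel vanishing. We prove that it is the $\A^1$-localization of $K$-theory for all tame quotient stacks, whereas for wild stacks the $\A^1$-localization need not satisfy cdh descent.
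\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Write $\Stk$ for the $2$-category of quasi-compact quasi-separated algebraic stacks with affine stabilizers. For $\fX\in\Stk$, let $K(\fX)$ be the nonconnective $K$-theory of perfect complexes on $\fX$ and $K_{\geq0}(\fX)$ its connective cover. The formula by which Weibel defined the homotopy $K$-theory of schemes \cite{Weibel} makes sense for $\fX$, and we denote the result by
\[
\KW(\fX)=\lvert K(\Delta^\bullet\times\fX)\rvert .
\]
On schemes, $\KW$ is a cdh sheaf, by theorems of Haesemeyer \cite{Haesemeyer} and Cisinski \cite{Cisinski}.

Hoyois \cite[Theorem 1.3]{Hoyois} constructed a homotopy invariant, Bott periodic cdh sheaf $\KH$ on a $2$-category $\mathrm{tqStk}_B$ of quotients of locally quasi-projective schemes by tame, hence linearly reductive, groups. It agrees with $K$ on regular stacks. He identified it with $\KW$ when the group is an extension of a finite group by a locally diagonalizable one. Cdh descent for $\KW$ was then established by Hoyois--Krishna \cite{HK} and Khan--Ravi \cite{KR} for stacks with separated diagonal and \emph{nice} stabilizers, that is, extensions of tame finite groups by groups of multiplicative type. The appendix of \cite{KR} also treats stacks that are Nisnevich-locally quotients by linearly reductive groups. For nice stabilizers there are refinements for other localizing invariants \cite{BKRS,ES}, and Levy and Sosnilo \cite{LS} proved that $\KW$ is nil-invariant on quasi-geometric stacks with connective perfect generation.

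These descent theorems do not apply to actions of $\Z/p$, $\mathbb G_a$ or $\GL_2$ in characteristic $p$. Even in characteristic zero, they require a local presentation of the stack as a quotient. We remove the hypotheses of tameness, of quasi-projectivity, and of being a quotient, locally or globally.

Call $\fX\in\Stk$ \emph{admissible} if it has finite quasi-coherent cohomological dimension and admits a separated representable \'etale cover by a stack with the resolution property. The stacks in $\mathrm{tqStk}_B$ are admissible, as are all $\Q$-stacks with the resolution property. For $\fX$ noetherian, let $d(\fX)$ be the least Krull dimension of a scheme that is faithfully flat and of finite type over $\fX$, and let $\Rep_\fX$ be the category of representable $\fX$-stacks of finite type.

\begin{theorem}\label{thm:main}
There is a cdh sheaf of $E_\infty$-ring spectra $\KH$ on $\Stk$, together with $E_\infty$-maps $K\to\KW\to\KH$, such that the following hold.
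\begin{enumerate}
\item $K(\fX)\simeq\KH(\fX)$ for every regular noetherian $\fX\in\Stk$.
\item $\KH(\fX)\simeq\KH(\fY)$ for every torsor $\fY\to\fX$ under a vector bundle.
\item $\KH$ satisfies the projective bundle formula, and $\KH(\fV\textnormal{ on }\fX)\simeq\KH(\fX)$ as $\KH(\fX)$-modules for every vector bundle $\fV\to\fX$.
\item $\KW(\fX)\simeq\KH(\fX)$ for every admissible $\fX$.
\item Let $\fX$ be noetherian with quasi-affine diagonal and $d(\fX)<\infty$. On $\Rep_\fX$, the map $K_{\geq0}\to\KH$ is a cdh sheafification.
\end{enumerate}
\end{theorem}

Here cdh descent refers to arbitrary representable proper morphisms of finite presentation, not only to projective ones. Property (4) removes the restriction on the group in Hoyois's comparison:

\begin{corollary}\label{cor:tame}
On all of $\mathrm{tqStk}_B$, the theory constructed in \cite{Hoyois} coincides with $\KW$ and with $\KH$. Moreover, $\KW$ takes every abstract blowup square of admissible stacks to a cartesian square.
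\end{corollary}

For schemes, property (5) is due to Kerz, Strunk, and Tamme \cite[Theorem 6.3]{KST}. For stacks, statements of this kind were obtained assuming resolution of singularities, in \cite[Corollary 1.4]{Hoyois} and, for nice stabilizers, in \cite{EKS}. Our proof also gives the following vanishing theorem. The earlier ones \cite{HK,BKRS} assume nice stabilizers; in that case, \cite{HK} has a bound that may be sharper and \cite{BKRS} treats $K$ itself.

\begin{theorem}\label{thm:vanishing}
If $\fX$ is noetherian with quasi-affine diagonal, then $\KH_i(\fX)=0$ for $i<-d(\fX)$.
\end{theorem}

One would like to take $\KH=\KW$ in Theorem~\ref{thm:main}. This is impossible, and the condition on cohomological dimension cannot be dropped from (4):

\begin{theorem}\label{thm:counter}
Let $\fX$ be the classifying stack of $\Z/2$ over $\Z/8$. Then $[\O]-[\mathrm{sgn}]\in\KW_0(\fX)$ has infinite order and restricts to zero on $\fX_{\mathrm{red}}$. Thus $\KW$ is not a cdh sheaf on $\Stk$, even rationally.
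\end{theorem}

Let us comment on the proofs. We define $\KH$ as the right Kan extension of $\KW$ from quotients of algebraic spaces by split tori. This is modelled on the lisse extension of \cite{KR}, which starts from algebraic spaces and produces a completion of $K$-theory; by (1), allowing tori removes the completion. Cdh descent is then inherited from the theorem of Khan and Ravi, and the work lies in (1), (4), and (5). For (1), we construct smooth atlases by torus quotients along which both $\KH$ and $G$-theory satisfy descent. For (4), we show that $\KW$ is invariant under vector bundle torsors over admissible stacks, although these need not split Nisnevich-locally. Related invariance statements in characteristic zero appear in \cite[\S6]{EKS}, where the tools are cdh descent and resolution of singularities. Our argument uses neither.

We do not treat non-affine stabilizers. We also do not know whether (4) holds for every stack of finite cohomological dimension, nor whether (5) needs the hypothesis on the diagonal.

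\subsection*{Outline}
In \S\ref{sec:local}, we collect structure results for stacks. In \S\ref{sec:torsors}, we prove that $\KW$ is homotopy invariant on admissible stacks. In \S\ref{sec:KH}, we define $\KH$ and prove cdh descent and properties (2)--(4). Property (1) is proved in \S\ref{sec:regular}, property (5) and Theorem~\ref{thm:vanishing} in \S\ref{sec:sheafification}, and Theorem~\ref{thm:counter} in \S\ref{sec:counter}.

\subsection*{Notation and terminology}
A \emph{stack} is an object of $\Stk$, and \emph{representable} means representable by algebraic spaces. The letters $T$ and $T'$ denote split tori over $\Z$, and $\fG_x$ is the residual gerbe at a point $x$. We write $\QCoh(\fX)$ for the stable $\infty$-category of quasi-coherent complexes. By the theorem of Totaro and Gross \cite{Gross}, a stack has the resolution property if and only if it is quasi-affine over some $\B\GL_n$.

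A Nisnevich square over $\fX$ is formed by a quasi-compact open substack and a representable \'etale morphism that is an isomorphism over its reduced complement. An abstract blowup square is formed by a closed immersion and a representable proper morphism that is an isomorphism over its complement, both of finite presentation. By a \emph{cdh sheaf} we mean a presheaf of spectra that vanishes on $\emptyset$ and takes these squares to cartesian squares; as usual, this is descent for the topology they generate. A presheaf is \emph{homotopy invariant} if it inverts vector bundle torsors.

\section{Admissible and toral stacks}\label{sec:local}

A stack is \emph{linearly fundamental} if it is affine over some $\B\GL_n$ and has cohomological dimension $0$. Examples are stacks affine over $\B T$ and residual gerbes with linearly reductive stabilizer. We use the local structure theorem in the following form.

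\begin{theorem}[{\cite[Theorems 1.4--1.6]{AHHLR}}]\label{thm:local}
Let $x$ be a point of a stack $\fX$, and let $\fW_0\to\fG_x$ be smooth (resp.\ \'etale), with $\fW_0$ linearly fundamental. Then $\fW_0\to\fX$ factors through a smooth (resp.\ \'etale) morphism of stacks $\fW\to\fX$. Moreover:
\begin{enumerate}
\item[(a)] Given $\fX\to\B T$ such that $\fW_0\to\B T$ is representable, one can take $\fW$ affine over $\B T$.
\item[(b)] If $\fX$ has affine diagonal, $x$ has positive characteristic, and $\fW_0=\fG_x$, one can take $\fW$ linearly fundamental and affine over $\fX$.
\end{enumerate}
\end{theorem}

The next lemma is a form of \'etale d\'evissage, in the manner of Raynaud--Gruson and Rydh \cite{Rydh}.

\begin{lemma}\label{lem:devissage}
Let $p\colon\fW\to\fX$ be a separated representable \'etale surjection. There are quasi-compact open substacks $\fX=\fU_1\supset\dots\supset\fU_N=\emptyset$ and quasi-affine \'etale maps $\fH_d\to\fU_d$ that are isomorphisms over $\fU_d\minus\fU_{d+1}$, such that:
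\begin{enumerate}
\item[(a)] If $\fW$ has the resolution property, so does $\fH_d$.
\item[(b)] If $p$ is affine, $\fW$ has cohomological dimension $0$, and $\fX$ has finite cohomological dimension, then $\fH_d$ has cohomological dimension $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fC_d$ be the complement of all diagonals in the $d$-fold fiber power of $p$; it is open and closed there. Let $\fU_d\subset\fX$ be its image and let $\pi\colon\fC_d\to\fH_d$ be the quotient by the free action of $\Sigma_d$. Then $\fH_d\to\fU_d$ is separated, representable, and \'etale, hence quasi-affine. It is an isomorphism over the locus where the geometric fibers of $p$ have exactly $d$ points. As $\pi$ is finite \'etale and surjective, $\pi_*$ is exact and preserves vector bundles, and the trace $\pi_*\pi^*\mathcal N\to\mathcal N$ is surjective for every quasi-coherent sheaf $\mathcal N$.

Since $\fC_d$ is quasi-affine over $\fW$, this proves (a). In (b), $\fC_d$ is affine over $\fW$, so $\pi_*\pi^*\mathcal N$ is acyclic. The cohomological dimension $m$ of $\fH_d$ is finite, and $H^m(\fH_d,-)$ is right exact. If $m$ were positive, this functor would therefore vanish.
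\end{proof}

If $\fX$ is admissible, then $\QCoh(\fX)$ is compactly generated, its compact objects are the perfect complexes, and every closed subset with quasi-compact complement is the support of a perfect complex \cite[Proposition 8.4 and Theorem C]{HR17}. Consequently, on admissible stacks, $K$ and $\KW$ take Nisnevich squares to cartesian squares and cofiltered limits with affine transition maps to colimits, and $K$ satisfies Bass's fundamental theorem \cite[\S\S3--4]{HK}. A stack that is quasi-affine or quasi-projective over an admissible stack is admissible. The projective bundle formula holds for $K_{\geq0}$, $K$, and $\KW$ on all stacks, by the usual semi-orthogonal decomposition (see \cite{Khan}).

\begin{definition}
A stack is \emph{toral} if it admits a representable morphism to some $\B T$.
\end{definition}

A stack representable over a toral stack is toral. If $\fU$ and $\fV$ are toral, so is any fiber product $\fU\times_\fX\fV$, since it is representable over $\fU\times\fV$.

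\begin{lemma}\label{lem:toral}
Let $\fU\to\B T$ be representable. For every point $u$, the map $\fG_u\to\fU$ factors through an \'etale $\B T$-morphism $[\Spec A/T]\to\fU$. In particular, toral stacks are admissible.
\end{lemma}

\begin{proof}
The stabilizer of $u$ is diagonalizable, so Theorem~\ref{thm:local}(a) applies to $\fW_0=\fG_u$. The resulting morphisms are representable and separated, and finitely many of them cover $\fU$.
\end{proof}

Toral stacks are scalloped in the sense of \cite{KR}. The following is our only input on cdh descent.

\begin{theorem}[{\cite[Corollaries B and G]{KR}}]\label{thm:KR}
The presheaf $\KW$ takes Nisnevich squares and abstract blowup squares of toral stacks to cartesian squares.
\end{theorem}

\begin{remark}[Splitting principle]\label{rmk:splitting}
Call a morphism \emph{cellular} if it is a finite composite of vector bundle torsors and projective bundles of vector bundles of constant positive rank. Suppose that $F$ is homotopy invariant and satisfies the projective bundle formula. If $\fY\to\fX$ is cellular, then $F(\fX)$ is a retract of $F(\fY)$. We will apply this when $F$ is the fiber of a map between two such presheaves that is compatible with multiplication by line bundles.

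Given $\fX\to\B\GL_n$, put $\fX_T=\fX\times_{\B\GL_n}\B T$, where $T$ is the diagonal torus. Then $\fX_T\to\fX$ is cellular: one chooses a complete flag and then splits its steps one at a time. If $\fX\to\B\GL_n$ is representable, $\fX_T$ is toral.
\end{remark}

\section{Homotopy invariance of Weibel's construction}\label{sec:torsors}

For a small $\Z$-linear stable $\infty$-category $\mathcal C$, put $E(\mathcal C)=\lvert K(\mathcal C\otimes\Perf(\Delta^\bullet))\rvert$. This is an $\A^1$-invariant localizing invariant, and $E(\Perf(\fX))=\KW(\fX)$ for admissible $\fX$. The following proof works for any $\A^1$-invariant localizing invariant. Its first half is the $\odot$-construction of Land and Tamme \cite{LT} (see also \cite{BKRS}), carried out linearly over $\fX$.

\begin{proposition}\label{prop:line}
Let $\fX$ be a $\Q$-stack with the resolution property and $\pi\colon\fY\to\fX$ a torsor under a line bundle. Then $\KW(\fX)\simeq\KW(\fY)$.
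\end{proposition}

\begin{proof}
For an $E_1$-algebra $R$ in $\QCoh(\fX)$, let $\Perf(R)$ be the $\infty$-category of compact $R$-modules, and let $\bar E(R)$ be the cofiber of $E(\Perf(\fX))\to E(\Perf(R))$. We must show that $\bar E(A)=0$, where $A=\pi_*\O_\fY$.

Let $A'=(A\otimes A)/I^2$, where $I$ is the ideal of the diagonal, and let $p_1,p_2\colon A\to A'$ be the two inclusions. The sequence
\begin{equation}\label{eq:poincare}
0\to\O\to A\oplus A\xrightarrow{p_1-p_2}A'\to0
\end{equation}
is exact. Indeed, smooth-locally $A=\O[x]$ and $A'=A\oplus A\,dx$, the last map is $(f,g)\mapsto(f-g,-dg)$, and we are in characteristic zero.

Let $\mathcal P$ be the $\infty$-category of triples $(M,N,u)$ with $M,N\in\Perf(A)$ and $u\colon p_1^*M\to p_2^*N$. The functors $j_1M=(M,0,0)$ and $j_2N=(0,N[1],0)$ form a semi-orthogonal decomposition of $\mathcal P$. By \eqref{eq:poincare}, the functor
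\[
i\colon\Perf(\fX)\to\mathcal P,\qquad i(P)=(\pi^*P,\pi^*P,\mathrm{id}),
\]
is fully faithful. Let $q\colon\mathcal P\to\mathcal Q$ be the idempotent completed quotient by its image. All these functors are $\Perf(\fX)$-linear. The cofiber sequence $i\to j_1\pi^*\to j_2\pi^*$ identifies $qj_1\pi^*$ with $qj_2\pi^*$; call this functor $c$. The object $c(\O)$ generates $\mathcal Q$ as a thick $\Perf(\fX)$-submodule. Since $\Perf(\fX)$ is rigid, Morita theory \cite[\S4.8.5]{HA} gives $\mathcal Q\simeq\Perf(J)$, where $J\in\QCoh(\fX)$ is the endomorphism algebra of $c(\O)$. It also shows that $qj_1$ and $qj_2$, as functors under $\Perf(\fX)$, are induced by algebra maps $\alpha_1,\alpha_2\colon A\to J$.

Let $\mathcal P_0$ be the arrow category of $\Perf(\fX)$. Pullback along $\pi$ gives a map from the exact sequence
\[
\Perf(\fX)\to\mathcal P_0\xrightarrow{\mathrm{fib}}\Perf(\fX)
\]
to the exact sequence $\Perf(\fX)\to\mathcal P\to\mathcal Q$, which is the identity on the left and $c$ on the right. Hence the cofiber of $E(\mathcal P_0)\to E(\mathcal P)$ is $\bar E(J)$. Computing this cofiber with the semi-orthogonal decompositions instead, we find that
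\begin{equation}\label{eq:odot}
(\bar E(\alpha_1),\bar E(\alpha_2))\colon\bar E(A)\oplus\bar E(A)\to\bar E(J)
\end{equation}
is an equivalence.

We now show that $\alpha_1$ and $\alpha_2$ are $\A^1$-homotopic. Let $L\subset A$ be the rank $2$ bundle of functions of degree at most $1$. Then $A$ is the free $E_1$-algebra on the pointed object $\O\to L$. This can be checked smooth-locally, where it says that $\O[x]$ is the free associative algebra on one generator. Thus algebra maps $A\to R$ are the same as maps $L\to R$ under $\O$. The map $(\mathrm{ev}_0,\mathrm{ev}_1)\colon J[t]\to J\times J$ has a section under $\O$, namely $(a,b)\mapsto(1-t)a+tb$. So $(\alpha_1,\alpha_2)$ lifts to an algebra map $A\to J[t]$.

By $\A^1$-invariance, $\bar E(\alpha_1)\simeq\bar E(\alpha_2)$. The equivalence \eqref{eq:odot} therefore vanishes on the antidiagonal copy of $\bar E(A)$, which must be zero.
\end{proof}

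\begin{theorem}\label{thm:torsor}
If $\fX$ is admissible and $\fY\to\fX$ is a vector bundle torsor, then $\KW(\fX)\simeq\KW(\fY)$.
\end{theorem}

\begin{proof}
For $\fU\to\fX$, let $F(\fU)$ be the fiber of $\KW(\fU)\to\KW(\fU\times_\fX\fY)$. If the torsor splits over $\fU$, scaling is an $\A^1$-contraction onto the zero section, so $F(\fU)=0$. By Lemma~\ref{lem:devissage}(a) and Nisnevich excision, we may assume that $\fX$ has the resolution property. It then has affine diagonal.

Over a flag bundle, $\fY$ becomes a tower of torsors under line bundles. Hence $F(\fX_\Q)=0$, by the projective bundle formula and Proposition~\ref{prop:line}. As $F(\fX_\Q)=\colim_nF(\fX[1/n])$, it suffices to show that $F(\fX)\simeq F(\fX[1/n])$ for every $n\geq1$.

Let $x$ be a point at which $n$ vanishes. The gerbe $\fG_x$ has finite cohomological dimension and positive characteristic, so its stabilizer is linearly reductive \cite[Theorem 1.2]{HR15}. By Theorem~\ref{thm:local}(b) and quasi-compactness, there is an affine \'etale map $\fW\to\fX$, with $\fW$ of cohomological dimension $0$, whose image $\fU$ contains all such points. Apply Lemma~\ref{lem:devissage}(b) to $\fW\to\fU$. The torsor splits over each $\fH_d$, hence over its open substacks. By Nisnevich excision, $F(\fU)=F(\fU[1/n])=0$. We conclude using the open cover $\fX=\fU\cup\fX[1/n]$.
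\end{proof}

\section{Homotopy $K$-theory of stacks with affine stabilizers}\label{sec:KH}

\begin{definition}
The \emph{homotopy $K$-theory} of a stack $\fX$ is the $E_\infty$-ring spectrum
\[
\KH(\fX)=\lim_{\fU\to\fX}\KW(\fU),
\]
where the limit is over all morphisms, representable or not, from toral stacks.\footnote{We take stacks in a fixed universe and form the limit in a larger one.}
\end{definition}

There is an evident $E_\infty$-map $\KW\to\KH$, which is an equivalence on toral stacks. Suppose that $\fY\to\fX$ is representable or that $\fY$ is toral. Then $\fU\mapsto\fU\times_\fX\fY$ is a functor from toral $\fX$-stacks to toral $\fY$-stacks. It is a right adjoint, hence cofinal, so that
\begin{equation}\label{eq:bc}
\KH(\fY)\simeq\lim_{\fU\to\fX}\KW(\fU\times_\fX\fY).
\end{equation}

\begin{proof}[Proof of cdh descent and of Theorem~\ref{thm:main}(2)--(4)]
Nisnevich squares, abstract blowup squares, vector bundle torsors, and projective bundles consist of representable morphisms and are stable under base change. By \eqref{eq:bc}, cdh descent, homotopy invariance, and the projective bundle formula for $\KH$ follow from the same properties of $\KW$ on toral stacks. These hold by Theorem~\ref{thm:KR}, Lemma~\ref{lem:toral}, and Theorem~\ref{thm:torsor}.

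Let $\fV=\V(\mathcal E)$. The complement of the zero section in $\P(\mathcal E\oplus\O)$ is a line bundle over $\P(\mathcal E)$. By Zariski excision and homotopy invariance, $\KH(\fV\text{ on }\fX)$ is thus the fiber of $\KH(\P(\mathcal E\oplus\O))\to\KH(\P(\mathcal E))$. The projective bundle formula identifies this module with $\KH(\fX)$.

For (4), Lemma~\ref{lem:devissage}(a) reduces us to the case where $\fX$ is quasi-affine over $\B\GL_n$. By Theorem~\ref{thm:torsor} and Remark~\ref{rmk:splitting}, the fiber of $\KW\to\KH$ at $\fX$ is a retract of its fiber at the toral stack $\fX_T$, which is zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tame}]
The theory of \cite[\S4]{Hoyois} is defined as the reflection of $K_{\geq0}$ into homotopy invariant, Nisnevich excisive, Bott periodic modules. It is shown there that $\KW$ is the reflection into $\A^1$-invariant, Nisnevich excisive, Bott periodic modules. By Theorem~\ref{thm:torsor}, the two coincide. The rest follows from (4) and cdh descent for $\KH$.
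\end{proof}

For stacks with the resolution property, tame or not, the failure of homotopy invariance accounts for the whole difference between $\KW$ and $\KH$. The averaging argument below is that of Doi's total integrals \cite{Doi}.

\begin{proposition}
If $\fX$ has the resolution property, there is a cofiltered system of vector bundle torsors $\fX_\lambda\to\fX$ with $\KH(\fX)\simeq\colim_\lambda\KW(\fX_\lambda)$.
\end{proposition}

\begin{proof}
Choose a quasi-affine map $\fX\to\B\GL_n$, and let $p\colon\Spec\Z\to\B\GL_n$ be the atlas. The regular representation $\mathcal F=p_*\O$ is the union of its finitely generated subrepresentations $\mathcal F_\lambda$ containing the constant function $e=1$. Each $\fM_\lambda=\Spec(\Sym(\mathcal F_\lambda)/(e-1))$ is a vector bundle torsor over $\B\GL_n$. Let $\fM=\lim\fM_\lambda$. A quasi-coherent $\O_\fM$-module $\mathcal N$, viewed on $\B\GL_n$, is a retract of $\mathcal F\otimes\mathcal N=p_*p^*\mathcal N$, via $e$ and multiplication. So $\fM$ has cohomological dimension $0$.

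Let $\fX_\lambda$ and $\fX_\infty$ be the pullbacks of $\fM_\lambda$ and $\fM$ to $\fX$. Then $\fX_\infty$ is admissible. By \eqref{eq:bc}, Theorem~\ref{thm:torsor}, and continuity of $\KW$ on toral stacks, $\KH(\fX)\simeq\KH(\fX_\infty)$, and this is $\KW(\fX_\infty)$ by (4). Finally, $\Perf(\fX_\infty\times\Delta^m)=\colim\Perf(\fX_\lambda\times\Delta^m)$: perfect complexes on these stacks are bounded complexes of vector bundles, and cohomology commutes with filtered colimits of quasi-coherent sheaves.
\end{proof}

\section{Toral atlases and regular stacks}\label{sec:regular}

The following atlases are an equivariant counterpart of the smooth-Nisnevich covers by schemes studied in \cite{DH}.

\begin{proposition}\label{prop:atlas}
Let $\fX$ be a noetherian stack. There exist a smooth morphism $\fW\to\fX$ with $\fW$ toral, a finite stratification of $\fX$ by reduced locally closed substacks $\fZ_j$, and cellular morphisms $\fZ_j'\to\fZ_j$, such that each $\fZ_j'\to\fX$ factors through $\fW$.
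\end{proposition}

\begin{proof}
Finite disjoint unions of toral stacks are toral. By noetherian induction, it is thus enough to treat some nonempty open substack of a given nonempty reduced closed substack $\fZ$. Let $x$ be a generic point of $\fZ$. Every coherent sheaf on $\fG_x$ is locally free, so there is a quasi-affine map $\fG_x\to\B\GL_n$. Then $(\fG_x)_T=[Y/T]$ with $Y$ quasi-affine. Choose homogeneous functions $f_1,\dots,f_r$ on $Y$ whose nonvanishing loci are affine and cover $Y$. Let $Y'\subset Y\times\A^r$ be defined by $\sum f_it_i=1$, where $\deg t_i=-\deg f_i$. This is Jouanolou's device: $Y'$ is affine, and $\fW_0=[Y'/T]$ is a vector bundle torsor over $[Y/T]$. Hence $\fW_0\to\fG_x$ is cellular.

The map $\fW_0\to\fG_x\times\B T$ is smooth, because its pullback to $\fG_x$ is $Y'\to\fG_x$. Its target is a residual gerbe of $\fX\times\B T$. By Theorem~\ref{thm:local}(a), $\fW_0\to\fX\times\B T$ factors through a smooth map $\fW\to\fX\times\B T$ with $\fW$ affine over $\B T$. In particular, $\fW$ is toral and smooth over $\fX$.

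Finally, $\fG_x$ is the limit of a system of open neighborhoods of $x$ in $\fZ$ with affine transition maps. The cellular morphism $\fW_0\to\fG_x$ and the $\fX$-morphism $\fW_0\to\fW$ spread out to one of these neighborhoods.
\end{proof}

Fix such a morphism $\fW\to\fX$, a representable map $\fW\to\B T$, and let $\fW_\bullet$ be the \v Cech nerve of $\fW\to\fX$. All its terms are toral. The map $\fW\to\fX\times\B T$ is representable, and it is smooth since its pullback to $\fX$ is a $T$-torsor over $\fW$.

\begin{lemma}\label{lem:lift}
Let $\fU\to\fX$ be a morphism with $\fU$ toral, and let $u$ be a point of $\fU$. There is a representable \'etale map $\fU'\to\fU$ such that $\fG_u\to\fU$ factors through $\fU'$ and $\fU'\to\fX$ factors through $\fW$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:toral}, we may assume that $\fU=[\Spec A/T']$, where $A$ is graded by the characters of $T'$. Then $\fG_u=[\Spec k/T']$, where $k$ is obtained from the quotient of $A$ by a homogeneous prime by inverting the nonzero homogeneous elements. Every graded $k$-module has a homogeneous basis. Hence vector bundle torsors over $\fG_u$ are split, and vector bundles on $\fG_u$ are sums of line bundles, all of which extend to $\fU$. It follows that every cellular morphism to $\fG_u$ has a section.

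Being reduced with a single point, $\fG_u$ maps into some stratum $\fZ_j$. It therefore lifts to $\fZ_j'$, and so to $\fW$. Extend the composite $\fG_u\to\fW\to\B T$ to $\fU$, and put $\fV=\fU\times_{\fX\times\B T}\fW$. Then $\fV\to\fU$ is smooth and representable, and it has a section over $\fG_u$. This section factors through a residual gerbe of $\fV$. By Lemma~\ref{lem:toral}, it factors through an \'etale map $[\Spec B/T']\to\fV$. We obtain a smooth graded $A$-algebra $B$ and a graded $A$-algebra map $B\to k$.

Let $I$ be the kernel of $B\otimes_Ak\to k$. Clearing denominators, we can find homogeneous $b_1,\dots,b_s\in B$ whose images lie in $I$ and form a basis of $I/I^2\simeq\Omega_{B/A}\otimes_Bk$. By the Jacobian criterion, $B'=B/(b_1,\dots,b_s)$ is \'etale over $A$ along the image of $\Spec k$. We take for $\fU'$ a quasi-compact open neighborhood of this point in the \'etale locus of $[\Spec B'/T']$.
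\end{proof}

\begin{proposition}\label{prop:descent}
For $\fX$ noetherian, $\KH(\fX)\simeq\Tot\KW(\fW_\bullet)$.
\end{proposition}

\begin{proof}
By \eqref{eq:bc}, it suffices to show that the fiber $F(\fU)$ of $\KW(\fU)\to\Tot\KW(\fU\times_\fX\fW_\bullet)$ vanishes for every toral $\fX$-stack $\fU$. The presheaf $F$ satisfies Nisnevich excision. It vanishes on $\fU$ if $\fU\to\fX$ factors through $\fW$, for then the \v Cech nerve is split. In general, the maps $\fU'\to\fU$ of Lemma~\ref{lem:lift} form a Nisnevich covering. By \cite[\S2.3]{HK}, $\fU$ is then built by finitely many Nisnevich squares from quasi-compact open substacks of a finite disjoint union of the $\fU'$. Hence $F(\fU)=0$.
\end{proof}

For a noetherian stack $\fY$, let $G(\fY)$ be the $K$-theory of $\Coh(\fY)$. It is also the nonconnective $K$-theory of bounded coherent complexes \cite{Barwick,AGH}, so it is contravariant for maps of finite Tor-dimension. It satisfies localization and the projective bundle formula (see \cite{Khan}). Homotopy invariance follows by Quillen's argument \cite[\S7]{Quillen}, which we recall for later use. A torsor of rank $r$ over $\fY$ is the complement of a hyperplane in a $\P^r$-bundle. The pushforward from the hyperplane sends $\O(-i)$ to $\O(-i)-\O(-i-1)$ for $0\leq i<r$, so its cofiber is the copy of $G(\fY)$ spanned by $\O$.

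\begin{proposition}\label{prop:G}
For $\fX$ noetherian, $G(\fX)\simeq\Tot G(\fW_\bullet)$.
\end{proposition}

\begin{proof}
For $\fY\in\Rep_\fX$, let $F(\fY)$ be the fiber of $G(\fY)\to\Tot G(\fY\times_\fX\fW_\bullet)$. The totalization can be computed using only the face maps, which are flat. Hence $F$ inherits localization sequences, homotopy invariance, and the projective bundle formula. We have $F(\fZ_j')=0$ since the \v Cech nerve splits over $\fZ_j'$. So $F(\fZ_j)=0$ by Remark~\ref{rmk:splitting}, and $F(\fX)=0$ by localization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
On regular noetherian stacks, bounded coherent complexes are perfect, so $G\simeq K\simeq\KW$. If $\fX$ is regular, so is every $\fW_n$. By Propositions \ref{prop:descent} and~\ref{prop:G}, the map $K(\fX)\to\KH(\fX)$ is the totalization of the equivalence $K(\fW_\bullet)\to\KW(\fW_\bullet)$.
\end{proof}

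\section{The cdh sheafification of $K$-theory}\label{sec:sheafification}

In this section, $\fX$ is noetherian with quasi-affine diagonal. These conditions are inherited by objects of $\Rep_\fX$. As in \cite{KS,KST}, flatification will take the place of resolution of singularities.

Suppose first that $\fX$ is integral. A \emph{modification} of $\fX$ is a representable proper birational map $\fX'\to\fX$ with $\fX'$ integral. Modifications form a cofiltered poset. For a presheaf $F$ and an $\fX$-stack $\fY$, put
\[
\hat F_\fX(\fY)=\colim_{\fX'}F(\fY_{\fX'}),\qquad \hat F(\fX)=\hat F_\fX(\fX).
\]
The \emph{torsion} of a sheaf on $\fY_{\fX'}$ consists of the sections that vanish over a dense open substack of $\fX'$. Sheaves flat over $\fX'$ have no torsion.

\begin{lemma}\label{lem:flat}
Let $\fY\to\fX$ be quasi-projective and let $\mathcal N$ be a coherent sheaf on $\fY$. For all sufficiently fine modifications $\fX'$, the quotient of $\mathcal N_{\fX'}$ by its torsion is flat over $\fX'$.
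\end{lemma}

\begin{proof}
Extending $\mathcal N$ to a compactification, we may assume that $\fY\to\fX$ is projective. Quot schemes commute with base change, so they are defined over $\fX$. By generic flatness, $\mathcal N$ gives a section over a dense open substack of the Quot scheme of $\mathcal N$ for some Hilbert polynomial. Its closure is a modification $\fX'$. On $\fX'$ and on every finer modification, the universal quotient of $\mathcal N_{\fX'}$ is flat and has torsion kernel.
\end{proof}

Because the diagonal of $\fX$ is quasi-affine, every affine scheme of finite type over $\fX$ is quasi-affine, hence quasi-projective, over $\fX$.

\begin{lemma}\label{lem:quotient}
Some modification of $\fX$ admits a representable morphism to some $\B\GL_n$.
\end{lemma}

\begin{proof}
Let $p\colon P\to\fX$ be a smooth surjection from an affine scheme. There is a coherent subsheaf $\mathcal F\subset p_*\O_P$ such that $P\to\V(\mathcal F)$ is an immersion. By Lemma~\ref{lem:flat}, there is a modification on which the quotient $\mathcal E$ of $\mathcal F_{\fX'}$ by its torsion is locally free. Since $P_{\fX'}$ is flat over $\fX'$, the immersion $P_{\fX'}\to\V(\mathcal F_{\fX'})$ factors through $\V(\mathcal E)$. The stabilizer of a geometric point of $\fX'$ acts freely on the nonempty fiber of the algebraic space $P_{\fX'}$. It therefore acts faithfully on the fiber of $\mathcal E$, so the map classifying $\mathcal E$ is representable.
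\end{proof}

\begin{lemma}\label{lem:t}
Let $\fY\to\fX$ be smooth. Then $\colim_{\fX'}\Perf(\fY_{\fX'})$ has a bounded $t$-structure whose heart is $\mathcal A(\fY)=\colim_{\fX'}\Coh(\fY_{\fX'})$, the latter colimit being formed with underived pullbacks.
\end{lemma}

\begin{proof}
Call a coherent sheaf on $\fY_{\fX'}$ \emph{stable} if it is perfect and its derived pullback to every finer modification is a sheaf. It suffices to show that, on a sufficiently fine modification, the underived pullback of a given coherent sheaf is stable and the derived pullback of a given perfect complex has stable cohomology sheaves. Indeed, the standard truncations of a perfect complex are then eventually perfect and compatible with pullback, so they define the required $t$-structure.

Both claims are smooth-local on $\fY$. Replacing $\fX$ by a modification, we may assume that the given object is defined on $\fY$ and that $\fY$ is an affine scheme. A coherent sheaf on $\fY_{\fX'}$ that is flat over $\fX'$ is perfect, by smoothness, and hence stable. The cokernel of an injection between two such sheaves is stable too: on a finer modification, the map is generically injective and its source has no torsion.

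Now represent the complex by a bounded complex of vector bundles, or present the sheaf as the cokernel of a map of vector bundles. If $\delta$ is one of the differentials, the image of $\delta_{\fX'}$ is the quotient of $(\operatorname{im}\delta)_{\fX'}$ by its torsion. By Lemma~\ref{lem:flat}, we can make all these images flat over $\fX'$. The kernels are then flat as well, and the cokernels and cohomology sheaves are stable.
\end{proof}

\begin{proposition}\label{prop:RZ}
If $\fX$ is integral, the map $\widehat{K_{\geq0}}(\fX)\to\widehat{\KH}(\fX)$ is an equivalence.
\end{proposition}

\begin{proof}
For $\fY$ smooth over $\fX$, put $C(\fY)=\colim_{\fX'}K_{\geq0}(\fY_{\fX'})$. By Lemma~\ref{lem:t} and the theorem of the heart \cite{Barwick}, this is the Quillen $K$-theory of the abelian category $\mathcal A(\fY)$.

Let $\fD\subset\fY$ be an effective Cartier divisor that is smooth over $\fX$. The restriction $\mathcal A(\fY)\to\mathcal A(\fY\minus\fD)$ is exact and essentially surjective. Morphisms between the restrictions of $\mathcal N$ and $\mathcal N'$ are given by $\colim_m\operatorname{Hom}(\mathcal N(-m\fD),\mathcal N')$, since this holds on each $\fY_{\fX'}$. So the restriction is a Serre quotient. An object $\mathcal N$ of its kernel has a finite filtration by the images of the maps $\mathcal N(-m\fD)\to\mathcal N$, whose graded pieces are killed by the ideal of $\fD$. The objects killed by this ideal form an abelian subcategory equivalent to $\mathcal A(\fD)$. Localization and d\'evissage \cite[\S5]{Quillen} give a cofiber sequence of connective spectra
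\begin{equation}\label{eq:loc}
C(\fD)\to C(\fY)\to C(\fY\minus\fD).
\end{equation}
Since $C$ satisfies the projective bundle formula, the argument recalled in \S\ref{sec:regular} shows that $C$ is homotopy invariant.

Suppose that $\fY$ is also toral. For $n\geq1$, Bass's fundamental theorem exhibits $\pi_{-n}\hat K_\fX(\fY)$ as a quotient of the cokernel of
\[
\pi_0C(\fY\times\Gm^{n-1}\times\A^1)\to\pi_0C(\fY\times\Gm^n),
\]
which is zero by \eqref{eq:loc}. Thus $C(\fY)\simeq\hat K_\fX(\fY)$. The same applies to $\fY\times\Delta^m$, so that $C(\fY)\simeq\widehat{\KW}_\fX(\fY)\simeq\widehat{\KH}_\fX(\fY)$.

By Lemma~\ref{lem:quotient}, we may assume that $\fX$ is representable over $\B\GL_n$. By Remark~\ref{rmk:splitting}, the fiber of $C\to\widehat{\KH}_\fX$ at $\fX$ is a retract of its fiber at $\fX_T$, which we have just shown to vanish.
\end{proof}

We no longer assume that $\fX$ is integral, and we set $d(\emptyset)=-1$.

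\begin{lemma}\label{lem:dim}
Let $F$ be a presheaf of spectra on $\Rep_\fX$ that vanishes on $\emptyset$ and takes abstract blowup squares to cartesian squares. Suppose that $\hat F(\fY)$ is connective for every integral $\fY\in\Rep_\fX$. Then $F(\fY)$ is $(-d)$-connective whenever $d(\fY)\leq d<\infty$.
\end{lemma}

\begin{proof}
Pulling back to a flat cover, we see that $d(-)$ drops on nowhere dense closed substacks and, by the dimension inequality, does not increase under modifications. We argue by induction on $d$, starting with $d=-1$. As $F(\fY)\simeq F(\fY_{\mathrm{red}})$, we may assume that $\fY$ is reduced. An irreducible component and the union of the others form an abstract blowup square, and their intersection is nowhere dense. So we may assume that $\fY$ is integral.

Let $\fY'\to\fY$ be a modification, which is an isomorphism outside a nowhere dense $\fZ$ with preimage $\fZ'$. The fiber of $F(\fY)\to F(\fY')$ is that of $F(\fZ)\to F(\fZ')$, which is $(-d)$-connective by induction. Hence the fiber of $F(\fY)\to\hat F(\fY)$ is $(-d)$-connective, and so is $F(\fY)$.
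\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:vanishing} and \ref{thm:main}(5)]
Theorem~\ref{thm:vanishing} follows from Proposition~\ref{prop:RZ} and Lemma~\ref{lem:dim} for $F=\KH$.

Let $L$ be the reflection onto presheaves of spectra on $\Rep_\fX$ that vanish on $\emptyset$ and take abstract blowup squares to cartesian squares. For $\fY$ integral, we claim that $F\mapsto\hat F(\fY)$ inverts $L$-equivalences. This functor preserves colimits and kills the presheaf represented by $\emptyset$. It remains to consider the square of representable presheaves given by an abstract blowup $\fS'\to\fS$ with center $\fZ$. A map from a modification of $\fY$ to $\fS$ that does not factor through $\fZ$ lifts to $\fS'$ on a finer modification, by taking the closure of the generic lift. The lift is unique by separatedness. Our square therefore becomes a pushout of sets along an injection, which proves the claim.

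As $\KH$ is $L$-local, we have a map $LK_{\geq0}\to\KH$; let $F$ be its fiber. By the claim and Proposition~\ref{prop:RZ}, $\hat F(\fY)=0$ for all integral $\fY$. If $d(\fX)$ is finite, so is $d(\fY)$ for every $\fY\in\Rep_\fX$. Applying Lemma~\ref{lem:dim} to all shifts of $F$, we get $F=0$. Thus $K_{\geq0}\to\KH$ is an $L$-equivalence, and a fortiori a cdh-local equivalence, whose target is a cdh sheaf.
\end{proof}

\section{Failure of Weibel's formula for wild stacks}\label{sec:counter}

We prove Theorem~\ref{thm:counter}. The sign character is trivial modulo $2$, so it suffices to construct a homomorphism out of $\KW_0(\fX)$ under which $[\O]-[\mathrm{sgn}]$ has image of infinite order. It will be a Herbrand quotient, twisted by the family of characters $1+4a$ of $\Z/2$ over $(\Z/8)[a]$.

Let $S$ be a polynomial ring over $\Z$ in finitely many variables. A vector bundle on $\fX\times\Spec S$ is a finitely generated projective $S/8$-module $P$ with an involution $g$. Put $r=1+4a$, so that $r^2=1$ in $(\Z/8)[a]$. Let $\Phi(P)$ be the $2$-periodic complex of $S$-modules
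\[
\cdots\to P[a]\xrightarrow{g-r}P[a]\xrightarrow{g+r}P[a]\xrightarrow{g-r}P[a]\to\cdots.
\]

\begin{lemma}\label{lem:finite}
The homology modules of $\Phi(P)$ are finitely generated over $S$.
\end{lemma}

\begin{proof}
By the Quillen--Suslin theorem, $P/2$ is free, hence so is $P$. Lift $g$ to a matrix $\tilde g$ over $S$ and write $\tilde g^2=1+8N$. Since $S$ is torsion-free, $N$ commutes with $\tilde g$. Putting $c=a+2a^2-N$, we have $(\tilde g-r)(\tilde g+r)=-8c$. If $v$ and $w$ are vectors over $S[a]$ with $(\tilde g\mp r)v=8w$, then $cv=-(\tilde g\pm r)w$. So $c$ acts by zero on homology. The adjugate of $c$ is a polynomial in $c$, so $\det c$ acts by zero too. The homology modules are thus finitely generated over $S[a]/(8,\det c)$. This ring is finite over $S$, since $\det c$ is monic modulo $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
View $2$-periodic complexes as modules over $S[\beta^{\pm1}]$, with $\beta$ of degree $2$. Since $S$ is noetherian of finite global dimension, Lemma~\ref{lem:finite} shows that $\Phi(P)$ is perfect. It vanishes after inverting $2$. The functor $\Phi$ is exact, and $\Perf(\fX\times\Spec S)$ is the bounded derived category of vector bundles. Writing $\mathcal C=\Perf(\Z\text{ on }2)$, we obtain by totalization an exact functor
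\[
\Phi\colon\Perf(\fX\times\Spec S)\to\mathcal C\otimes\Perf(\Z[\beta^{\pm1}])\otimes\Perf(S).
\]
It is natural in $S$. Indeed, a map $S\to S'$ of polynomial rings has finite Tor-dimension and is Tor-independent of the terms $P[a]$, so the derived base change of $\Phi(P)$ is computed termwise. Taking $\Spec S=\Delta^\bullet$, and with $E$ as in \S\ref{sec:torsors}, we get a map
\[
\KW(\fX)\to E(\mathcal C\otimes\Perf(\Z[\beta^{\pm1}])).
\]

Now let $S=\Z$. For $P=\O$, the differentials on $(\Z/8)[a]$ are $-4a$ and $2(1+2a)$, and $1+2a$ is a unit. The homology is $(2)/(2)=0$ in one parity and $(4)/(4a)=\F_2$ in the other. For $P=\mathrm{sgn}$, the differentials are $-2(1+2a)$ and $4a$, so the parities are exchanged. Hence $[\O]-[\mathrm{sgn}]$ maps to $\pm2\,[\F_2[\beta^{\pm1}]]$.

We have $\pi_0E(\mathcal C)=K_0(\F_2)=\Z$, generated by $[\F_2]$. It remains to see that this group injects into $\pi_0E(\mathcal C\otimes\Perf(\Z[\beta^{\pm1}]))$. The kernel of the localization $\Perf(\Z[\beta])\to\Perf(\Z[\beta^{\pm1}])$ is $\Perf(\Lambda)$, where $\Lambda\simeq\Z\oplus\Z[-3]$ is the endomorphism algebra of the cone of $\beta$. Both $\Z[\beta]$ and $\Lambda$ have a weight grading of constant sign with $\Z$ in weight $0$, so they are $\A^1$-homotopy equivalent to $\Z$. The localization sequence thus reads
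\[
E(\mathcal C)\to E(\mathcal C)\to E(\mathcal C\otimes\Perf(\Z[\beta^{\pm1}])).
\]
The first map is induced by tensoring with the cone of $\beta\colon\Z[\beta][2]\to\Z[\beta]$. By additivity it is zero, which completes the proof.
\end{proof}

\end{document}
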